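# Local boundary data determine piecewise Lipschitz conductivities

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $n\ge3$, the Dirichlet-to-Neumann map on an arbitrary open piece of the boundary determines a piecewise Lipschitz scalar conductivity. The interfaces are unknown and need only be locally graphs of continuous functions. The same local argument determines bounded complex potentials from local data. It also shows that far-field data at one frequency determine an obstacle together with an unknown bounded medium around it.

## 1. Introduction

### 1.1 Results

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded connected Lipschitz domain, and let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. For the equation $\operatorname{div}(\gamma\nabla u)+qu=0$, the *local Dirichlet-to-Neumann map* is the bilinear form
$$\Lambda^\Gamma_{\gamma,q}(f,f')=\int_\Omega\gamma\nabla u\cdot\nabla v-quv ,$$
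where $f,f'\in H^{1/2}(\partial\Omega)$ are supported in $\Gamma$, $u$ is the solution with trace $f$, and $v\in H^1(\Omega)$ has trace $f'$.

A *chart* is a cylinder $C=B'\times(-h,h)$ in some orthonormal coordinates, with $B'\subset\mathbb R^{n-1}$ an open ball, together with the graph $\Sigma$ of a continuous function $B'\to(-h,h)$. The graph has measure zero and divides $C$ into two connected sides $C^\pm$. The chart is *adapted* to $\gamma$ if there are positive Lipschitz functions $\gamma^\pm$ on $\overline C$ with $\gamma=\gamma^\pm$ a.e. on $C^\pm$.

A real $\gamma\in L^\infty(\Omega)$ with $\operatorname{ess\,inf}\gamma>0$ is *piecewise Lipschitz* if there is a closed set $\mathcal Z\subset\overline\Omega$ with $\mathcal H^{n-1}(\mathcal Z)=0$ such that:

- every point of $\Omega\setminus\mathcal Z$ lies in an adapted chart;
- $\gamma$ is Lipschitz near every point of $\partial\Omega\setminus\mathcal Z$.

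The set $\mathcal Z$ allows junctions, and interfaces that reach the boundary. Nested layers and finite polyhedral partitions are examples.

**Theorem 1.** *If $\gamma_1,\gamma_2$ are piecewise Lipschitz and $\Lambda^\Gamma_{\gamma_1,0}=\Lambda^\Gamma_{\gamma_2,0}$, then $\gamma_1=\gamma_2$ a.e.*

**Theorem 2.** *Let $q_1,q_2\in L^\infty(\Omega;\mathbb C)$, and suppose $0$ is not a Dirichlet eigenvalue of either $\Delta+q_j$. If $\Lambda^\Gamma_{1,q_1}=\Lambda^\Gamma_{1,q_2}$, then $q_1=q_2$ a.e.*

A *scatterer* in $\mathbb R^3$ consists of the following.

- A bounded open set $D$, possibly empty, with $C^2$ boundary and connected exterior.
- A Lipschitz dissection of $\partial D$ into an open part where $u=0$ and an open part where $\partial_\nu u+i\lambda u=0$. Here $\lambda\ge0$ is bounded and continuous, and either part may be empty.
- An index $N\in L^\infty(\mathbb R^3\setminus\overline D)$ with $\operatorname{Im}N\ge0$ and $N=1$ outside a bounded set.

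The total field solves $(\Delta+k^2N)u=0$ and is a plane wave plus an outgoing wave.

**Theorem 3.** *Fix $k>0$. If two scatterers have the same far-field pattern for all incident and observation directions, then their obstacles, boundary conditions and indices coincide.*

### 1.2 Previous results

**Full data.** For $n\ge3$, uniqueness was proved for smooth conductivities by Sylvester and Uhlmann [SU], for $C^1$ conductivities by Haberman and Tataru [HT], and for Lipschitz conductivities by Caro and Rogers [CR]. Further work treats $W^{1,n}$ conductivities [Ha, P1] and Hölder conductivities in dimension three [P2]. None of these classes allows a jump across a hypersurface.

With jumps, Kohn and Vogelius [KV] treated piecewise analytic conductivities, and Isakov [I1] treated an unknown inclusion in a known background. In the plane every bounded, uniformly positive conductivity is determined [AP]. In dimension three a bounded measurable counterexample has been announced [O2].

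**Partial data.** The planar problem was solved by Imanuvilov, Uhlmann and Yamamoto [IUY]. For $n\ge3$ the classical results restrict the geometry [KSU, I2, KS], assume the coefficient is known near the boundary [AU], or concern the linearized problem [DKSU]. In 2026, Uhlmann and Wang [UW] obtained uniqueness near a boundary point in dimension three. OpenAI [O1] announced uniqueness from one arbitrary boundary patch for smooth Riemannian metrics.

**Buried obstacles.** At one frequency, an obstacle is determined when the surrounding medium is known [KP], or is piecewise homogeneous with known parameters [LZ]. Under contrast assumptions, the outer boundary of an inhomogeneous medium is determined whatever it contains [YZZ]. The simultaneous recovery in [LL] uses many frequencies.

**What is new.** To my knowledge:

- Theorem 1 is new even for $\Gamma=\partial\Omega$ and piecewise $C^\infty$ conductivities with smooth interfaces.
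- For conductivities without jumps, Theorems 1 and 2 pass from smooth coefficients to Lipschitz conductivities and bounded potentials, with $\Gamma$ arbitrary.
- Theorem 3 is the first fixed-frequency result in three dimensions in which both the obstacle and a general medium around it are unknown.

Unlike [O1], this paper treats only isotropic equations.

### 1.3 Method

Liu and Zhang [LZ], following Isakov [I1] and Kirsch and Kress [KK], turn the measurements into responses to sources placed in the region already identified. They move the sources up to the first unknown interface. Local a priori estimates then identify that interface regardless of what lies behind it.

We cross interfaces by this argument. To advance through a variable medium, where there is no jump to detect, we continue the source responses beyond the identified region. This leads to the following local theorem.

Let $V\subset\mathbb R^n$ be open and let $L=\Delta+\beta\cdot\nabla+q$ have complex $L^\infty_{\rm loc}$ coefficients. A *Green operator* for $L$ is a continuous linear map $G:L^2_c(V)\to H^2_{\rm loc}(V)$ with $LG=I$ and with $GL=I$ on $H^2_c(V)$. We say that $G_1$ and $G_2$ *agree on* an open set $W$ if $G_1F=G_2F$ in $W$ for all $F\in L^2_c(W)$.

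**Theorem 4.** *Let $G_j$ be Green operators for $L_j=\Delta+\beta_j\cdot\nabla+q_j$ that agree on a ball $B\subset V$, and let $p\in\partial B\cap V$. Then there are a connected neighbourhood $O$ of $p$ and $g\in C^1(O)\cap H^2_{\rm loc}(O)$, equal to $1$ on a nonempty open set, such that $L_1(gu)=gL_2u$ for all $u$. Equivalently,*
$$2\nabla g+(\beta_1-\beta_2)g=0,\qquad L_1g=q_2g\qquad\text{a.e. in }O.\tag{1}$$

To prove it, we construct an operator $T$ taking solutions of $L_2$ to solutions of $L_1$, such that $Tu(x)$ is controlled by $u$ on a small ball about $x$ (§3). A weighted estimate (§§4–6) then shrinks that ball to a point (§7).

As far as I know, the strategy of continuing a mixed Green kernel and shrinking the resulting transfer of solutions is due to [O1]; see also [P3], which treats smooth potentials on manifolds. No result of those papers is used. The main new tool is Proposition 12, which needs only bounded lower-order coefficients.

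Three further ideas are borrowed. The gluing of Carleman weights in Lemma 6 is Burq's [Bu]. Lemma 9 is a form of the Weitzenböck identity for trace-free symmetric tensors. Summing such identities with degree-dependent weights is in the spirit of Paternain and Salo [PS].

### 1.4 Standard facts

We use elliptic regularity, basic properties of spherical harmonics, and basic scattering theory [CK]. We also use the following.

**(U)** A solution of $Lu=0$ on a connected open set that vanishes on a nonempty open subset vanishes identically.

**(C)** [Hö, Ch. VIII] Let $\psi$ be smooth and real near a compact set $K$, with $\nabla\psi\ne0$ on $K$. Suppose $\psi''(\xi,\xi)+\psi''(\nabla\psi,\nabla\psi)>0$ on $K$ whenever $\xi\perp\nabla\psi$ and $|\xi|=|\nabla\psi|$. Then for large $\tau$ and all $u\in H^2$ supported in $K$,
$$\tau^3\|e^{\tau\psi}u\|^2+\tau\|e^{\tau\psi}\nabla u\|^2\le C\|e^{\tau\psi}\Delta u\|^2.$$

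**(G)** [GW, Theorem 1.1] For bounded, uniformly positive $\gamma$, the Dirichlet Green function of $-\operatorname{div}\gamma\nabla$ on a bounded domain lies between $0$ and $C|x-y|^{2-n}$. It is at least $c|x-y|^{2-n}$ when $|x-y|$ is at most half the distance from $y$ to the boundary.

## 2. Theorem 4 implies Theorems 1–3

Let $\mathcal G_j$ be the solution operator of $-\operatorname{div}(\gamma_j\nabla u)-q_ju=F$, for either a Dirichlet problem or the outgoing scattering problem. It is symmetric for the bilinear $L^2$ pairing. Throughout this section, either $q_1=q_2=0$ or $\gamma_1=\gamma_2=1$.

**Lemma 5.**

(a) *Suppose the coefficients agree on a connected open set $W$ in which unique continuation holds. If $\mathcal G_1,\mathcal G_2$ agree on a nonempty open set $W_0\subset W$, they agree on $W$.*

(b) *Suppose both $\gamma_j$ are locally Lipschitz on a connected open set $V$. If the coefficients and the operators $\mathcal G_j$ agree on some ball in $V$, they agree on $V$.*

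*Proof.* (a) For every $F$, the function $(\mathcal G_1-\mathcal G_2)F$ solves the homogeneous equation in $W$. For $F\in L^2_c(W_0)$ it vanishes on $W_0$, hence on $W$. By symmetry, for $F\in L^2_c(W)$ it vanishes on $W_0$, hence again on $W$.

(b) Consider the open set of points of $V$ near which the coefficients agree. Let $W$ be its component containing the given ball. By (a), the $\mathcal G_j$ agree on $W$.

If $W\ne V$, some ball in $W$ has a boundary point $p\in\partial W\cap V$. Apply Theorem 4 with $L_j=\Delta+\nabla\log\gamma_j\cdot\nabla+q_j$ and $G_jF=-\mathcal G_j(\gamma_jF)$.

If $\gamma_j=1$, then (1) gives $g\equiv1$ and $q_1=q_2$ on $O$. If $q_j=0$, then $L_1(g-1)=0$, so $g\equiv1$ by (U). In that case $\gamma_1/\gamma_2$ is constant on $O$, and the constant is $1$ because $O$ meets $W$. In both cases $p\in W$, a contradiction. ∎

### 2.1 From boundary data to sources

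Take a small cylinder $C_0$ about a point of $\Gamma$ in which $\partial\Omega$ is a graph, with $C_0\cap\Omega=C_0^+$ and $\overline{C_0}\cap\partial\Omega\subset\Gamma$. Put $\widetilde\Omega=\Omega\cup C_0$, and set $\gamma_j=1$, $q_j=0$ on $C_0^-$.

The Dirichlet problems on $\widetilde\Omega$ are uniquely solvable if $C_0$ is small. Otherwise, take $L^2$-normalized null solutions for cylinders shrinking to a point. They are bounded in $H^1$, so a subsequence converges in $L^2$ to a nonzero null solution in $H^1_0(\Omega)$, which is impossible.

Let $\mathcal G_j$ be the solution operators on $\widetilde\Omega$. *They agree on $C_0^-$.* Indeed, let $F\in L^2_c(C_0^-)$. The trace of $\mathcal G_1F$ on $\partial\Omega$ is supported in $\Gamma$. Inside $\Omega$, replace $\mathcal G_1F$ by the solution of the second equation with the same trace. Equality of the local Dirichlet-to-Neumann maps says that the new function is $\mathcal G_2F$.

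**Proof of Theorem 2.** Apply Lemma 5(b) with $V=\widetilde\Omega$. ∎

### 2.2 Proof of Theorem 1

Centre $C_0$ at a point of $\Gamma\setminus(\mathcal Z_1\cup\mathcal Z_2)$, and take it so small that it is adapted to both extended conductivities. The set $\Omega'=\widetilde\Omega\setminus(\mathcal Z_1\cup\mathcal Z_2)$ is connected, since a closed $\mathcal H^{n-1}$-null set does not disconnect a domain. For each $j$, every point of $\Omega'$ lies on the graph of arbitrarily small charts adapted to $\gamma_j$. Where $\gamma_j$ is Lipschitz, a flat graph serves.

Unique continuation holds in an adapted chart. A solution vanishing on an open set vanishes on one side, say $C^-$, by (U). It then solves $\operatorname{div}(\gamma^+\nabla u)=0$ in all of $C$, so it vanishes on $C$. Hence unique continuation holds in every connected open subset of $\Omega'$.

Let $W$ be the component containing $C_0^-$ of the set of points of $\Omega'$ near which $\gamma_1=\gamma_2$ a.e. By Lemma 5(a), the $\mathcal G_j$ agree on $W$. Suppose, for a contradiction, that there is $p\in\partial W\cap\Omega'$.

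**Step 1: a common interface.** We first note:

$(*)$ *If a chart $C\subset\Omega'$ satisfies $\emptyset\ne\partial W\cap C\subset\Sigma$, then exactly one side lies in $W$, and $\partial W\cap C=\Sigma$.*

Indeed, each side is contained in $W$ or disjoint from it, and at least one side meets $W$. If both did, we would have $\gamma_1=\gamma_2$ a.e. in $C$, and so $C\subset W$.

Take charts $C_j\subset\Omega'$ adapted to $\gamma_j$, with $p\in\Sigma_j$. By Lemma 5(b), $\partial W\cap C_1\cap C_2\subset\Sigma_1\cup\Sigma_2$. If some point of $\partial W\cap C_1\cap C_2$ lies on only one of the graphs, a small chart about that point is adapted to both conductivities. Otherwise $(*)$, applied to small subcharts of $C_1$ and $C_2$, gives $\Sigma_1=\partial W=\Sigma_2$ near $p$.

In either case there is a chart $C$ that meets $\partial W$ and is adapted to both conductivities. By Lemma 5(b) and $(*)$, we may label its sides so that $C^-\subset W$.

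**Step 2: singular sources show that $\gamma_1^+=\gamma_2^+$ on $\Sigma$.** Let $F\in L^2_c(C^-)$ be real and put $u=\mathcal G_1F$. The Dirichlet principle gives
$$\int Fu=\int F\,\mathcal G_2F\ge2\int Fu-\int\gamma_2|\nabla u|^2 .$$
Since $\int Fu=\int\gamma_1|\nabla u|^2$, we obtain
$$\int_{\widetilde\Omega}(\gamma_1-\gamma_2)|\nabla u|^2\le0.\tag{2}$$

Suppose $\gamma_1^+>\gamma_2^+$ at a point of $\Sigma$. In a small ball $B$ about it, $\gamma_1-\gamma_2\ge c>0$ on $C^+$ and $\gamma_1=\gamma_2$ on $C^-$. Choose a ball $B^+\subset B\cap C^+$ touching $\Sigma$ at a point $z\in B$. Take $F_i\ge0$ of integral one, supported in $C^-\cap B(z,1/i)$, and put $u_i=\mathcal G_1F_i$.

By (G) and Caccioppoli's inequality, $u_i$ is bounded in $L^1(\widetilde\Omega)$ and $\nabla u_i$ is bounded in $L^2(\widetilde\Omega\setminus B)$. By (2), $\nabla u_i$ is then bounded in $L^2(B^+)$. So $u_i$ is bounded in $L^{2n/(n-2)}(B^+)$.

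But (G) gives $u_i(x)\ge c(|x-z|+1/i)^{2-n}$ near $z$, and $|x-z|^{-2n}$ is not integrable on $B^+$. This is a contradiction. Exchanging the indices proves the claim.

**Step 3: removing the jump.** Replace both conductivities on $C^-$ by $\gamma_1^+$. The new conductivities are $\widetilde\gamma_j=\gamma_j+a$, with the same function $a$, which vanishes outside $C^-$. By Step 2, both are Lipschitz on $C$.

Their solution operators $\widetilde{\mathcal G}_j$ still agree on $C^-$. To see this, note that by density $\mathcal G_1$ and $\mathcal G_2$ also agree in $C^-$ on sources $\operatorname{div}H$, where $H\in L^2(C^-)^n$ is extended by zero. For $F\in L_c^2(C^-)$ put
$$u=\widetilde{\mathcal G}_1F=\mathcal G_1\big(F+\operatorname{div}(a\nabla u)\big),\qquad v=\mathcal G_2\big(F+\operatorname{div}(a\nabla u)\big).$$
Then $v=u$ on $C^-$. Hence $a\nabla v=a\nabla u$, and so $v=\widetilde{\mathcal G}_2F$.

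Lemma 5(b) now gives $\widetilde\gamma_1=\widetilde\gamma_2$ on $C$. Thus $C\subset W$, a contradiction. Hence $W=\Omega'$. ∎

### 2.3 Proof of Theorem 3

By Rellich's lemma, the total fields $u_j(\cdot,\theta)$ agree outside a large ball for each incident direction $\theta$. By reciprocity, the far field of $\mathcal G_jF$ in direction $-\theta$ is $(4\pi)^{-1}\int Fu_j(\cdot,\theta)$. A second application of Rellich's lemma shows that the $\mathcal G_j$ agree outside that ball. By Lemma 5(b), the indices and the $\mathcal G_j$ agree on the unbounded component $E$ of $\mathbb R^3\setminus(\overline{D_1}\cup\overline{D_2})$.

Suppose $D_1\ne D_2$. Both exteriors are connected, so after relabelling there is $p\in\partial E\setminus\overline{D_2}$. Then $p\in\partial D_1$, and near $p$ the exterior side of $\partial D_1$ lies in $E$. Move $p$ slightly so that it lies in one of the open parts of the dissection.

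Let $\nu$ be the exterior normal at $p$. Choose a nonzero $F\ge0$ in $C_c^\infty(B(\nu,1/2))$, and set
$$F_t(x)=t^{-2}F((x-p)/t),\qquad v_t=F_t*\frac1{4\pi|x|}.$$
Since $\|F_t\|_{L^{6/5}}=O(t^{1/2})$, both $v_t$ and $\mathcal G_2F_t$ tend to zero in $L^6$ near $p$. Moreover $\Delta(\mathcal G_2F_t-v_t)=-k^2N_2\mathcal G_2F_t$. Hence $\mathcal G_2F_t-v_t\to0$ in $C^1$ near $p$.

By scaling, $v_t(p)=c_1$ and $\partial_\nu v_t(p)=c_2/t$ with $c_1,c_2>0$. So for small $t$, the function $\mathcal G_2F_t$ satisfies neither boundary condition at $p$. This contradicts $\mathcal G_2F_t=\mathcal G_1F_t$ in $E$.

Thus $D_1=D_2$, $N_1=N_2$, and the total fields coincide. If the boundary conditions differed on an open piece of the boundary, the common total field would have zero Cauchy data there. It would then vanish identically by (U), which is impossible. ∎

## 3. A transfer operator of short range

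We now prove Theorem 4. After a dilation, assume $\overline{B(p,2)}\subset V$. For small $\varepsilon$, let $B(x_0,\varepsilon)\subset B$ be tangent to $\partial B$ at $p$. The Kelvin transform
$$u^*(x)=|x|^{2-n}u(x_0+\varepsilon x/|x|^2)$$
satisfies $\Delta u^*=\varepsilon^2|x|^{-4}(\Delta u)^*$. Replace $L_j$ and $G_j$ by the operators
$$u^*\mapsto\varepsilon^2|x|^{-4}(L_ju)^*,\qquad \varepsilon^2|x|^{-4}F^*\mapsto(G_jF)^*.$$
The form of $L_j$ and the conclusion of Theorem 4 are preserved. We are now in the following situation.

- The $G_j$ are Green operators on $\{|x|>\varepsilon\}$ and agree on $W=\{|x|>1\}$.
- The point $p$ has become a unit vector $e$.
- On $\mathcal A=\{1/2<|x|<3/2\}$, the coefficients $\beta_j,q_j$ are $O(\varepsilon)$.

Put
$$X=B(e,1/4),\qquad Y=B(e,1/2)\subset\mathcal A,\qquad\mathcal E=\{u\in H^1(Y):L_2u=0\}.$$
Fix $d\in(0,1/32]$, and take $\varepsilon$ small depending on $d$. In this section, constants may depend on everything except $\tau$ and the functions being estimated.

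**Lemma 6.** *For each unit vector $\theta$ there is a Lipschitz function $\Psi_\theta$ on $\{\varepsilon\le|x|\le4\}$ with*
$$|\Psi_\theta-\theta\cdot x|\le d/8\quad(1/2\le|x|\le3),\qquad\Psi_\theta\le-20\quad(|x|\le8\varepsilon),$$
*such that the estimate in (C) holds with weight $\Psi_\theta$ for all $u\in H^2_c(\{2\varepsilon<|x|<4\})$. It also holds with $L_j$ in place of $\Delta$.*

*Proof.* Let $\eta=d/112$, and choose a unit vector $\theta'$ with $0<|\theta'-\theta|\le\eta$. Put
$$\psi_\theta=\theta\cdot x+\eta(\log|x|+|x|^2),\qquad\Psi_\theta=\max(\psi_\theta,\psi_{\theta'}).$$
The two bounds hold when $\varepsilon$ is small.

The Hessian of $\log|x|$ has nonnegative trace on every two-dimensional plane. So (C) applies to $\psi_\theta$ away from its critical points. At a critical point $x=-|x|\theta$, and there $\psi_{\theta'}>\psi_\theta$.

Choose a cutoff $\zeta$ equal to $1$ near $\{\psi_\theta\ge\psi_{\theta'}\}$ and vanishing near these critical points. Applying (C) to $\zeta u$ gives
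$$\int_{\psi_\theta\ge\psi_{\theta'}}e^{2\tau\Psi_\theta}(\tau^3|u|^2+\tau|\nabla u|^2)\le C\int e^{2\tau\Psi_\theta}(|\Delta u|^2+|\nabla u|^2+|u|^2).$$
Add the corresponding estimate over $\{\psi_{\theta'}\ge\psi_\theta\}$. For large $\tau$ the lower-order terms, including those of $L_j$, are absorbed. ∎

**Lemma 7.** *Let $F\in L^2_c(\mathcal A)$ be supported in $\{\theta\cdot x\ge t+d\}$, and put $U=\mathcal A\cap\{\theta\cdot x<t\}$. There is $v\in H^1(U)$, depending linearly on $F$, with*
$$L_1v=0\ \text{ in }U,\qquad v=G_2F\ \text{ in }U\cap W,\qquad\|v\|_{H^1(U)}\le C\|F\|_{L^2}.$$

*Proof.* We may assume $|t|\le2$ and $\|F\|_{L^2}=1$. By Lemma 6 and duality, $\Delta$ has a right inverse on $\{2\varepsilon<|x|<4\}$ of norm $O(\tau^{-3/2})$ for the norm $\|e^{-\tau\Psi_\theta}\cdot\|_{L^2}$. By Caccioppoli's inequality, its gradient has norm $O(\tau^{-1/2})$ on $\{3\varepsilon<|x|<3\}$. A Neumann series gives $w_\tau$ on this smaller shell with
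$$L_2w_\tau=F,\qquad\|e^{-\tau\Psi_\theta}(|w_\tau|+|\nabla w_\tau|)\|\le C\|e^{-\tau\Psi_\theta}F\|\le Ce^{-\tau(t+7d/8)}.$$
Write $\|u\|_{\tau,E}=\|e^{-\tau(\theta\cdot x-t)}(|u|+|\nabla u|)\|_{L^2(E)}$. Then
$$\|w_\tau\|_{\tau,\{1/2<|x|<3\}}\le Ce^{-3\tau d/4},\qquad\|w_\tau\|_{H^1(\{3\varepsilon<|x|<8\varepsilon\})}\le Ce^{-18\tau}.$$

Take $\zeta\in C_c^\infty(\{3\varepsilon<|x|<3\})$ equal to $1$ on $\{4\varepsilon\le|x|\le5/2\}$. Then
$$L_2(\zeta w_\tau)=F-F_\tau-F'_\tau.$$
Here $F_\tau$ is supported in $\{5/2\le|x|\le3\}\subset W$ and has norm $O(e^{5\tau})$. The term $F'_\tau$ is supported in $\{3\varepsilon\le|x|\le4\varepsilon\}$ and has norm $O(e^{-18\tau})$.

Set $v_\tau=G_1F_\tau$. It solves $L_1v_\tau=0$ for $|x|<5/2$ and is $O(e^{5\tau})$ in $H^1_{\rm loc}$. Since the $G_j$ agree on $W$ and $G_2L_2=I$,
$$v_\tau=G_2F-w_\tau-G_2F'_\tau\qquad(1<|x|<5/2).\tag{3}$$
Hence $\|v_{\tau+1}-v_\tau\|_{\tau,\{1<|x|<5/2\}}\le Ce^{-3\tau d/4}$.

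Multiply $v_{\tau+1}-v_\tau$ by a cutoff supported in $\{4\varepsilon<|x|<5/2\}$ and equal to $1$ on $\{8\varepsilon\le|x|\le2\}$. Lemma 6 for $L_1$, with weight $\Psi_{-\theta}+t$, gives
$$\|v_{\tau+1}-v_\tau\|_{\tau,\mathcal A}\le Ce^{\tau d/8}\big(e^{\tau d/8}e^{-3\tau d/4}+e^{-18\tau}e^{5\tau}\big)\le Ce^{-\tau d/2}.$$
So $v_\tau$ converges in $H^1(U)$ as $\tau\to\infty$ through the integers. By (3), the limit equals $G_2F$ on $U\cap W$. ∎

**Proposition 8.** *There is a bounded linear map $T:\mathcal E\to C^{1,1/2}(\overline X)\cap H^2(X)$ such that $L_1Tu=0$ in $X$, $Tu=u$ in $X\cap W$, and*
$$|Tu(x)|+|\nabla Tu(x)|\le C\|u\|_{H^1(B(x,4d))}\qquad(x\in X).\tag{4}$$

*Proof.* Let $x\in\mathcal A$ and $F\in L^2_c(\mathcal A)$ with $\operatorname{dist}(x,\operatorname{supp}F)>d$. A partition of unity writes $F$ as a finite sum of functions $F_i$ supported in half-spaces $\{\theta_i\cdot y\ge t_i+d\}$ with $\theta_i\cdot x<t_i$. Let $\mathcal K_xF$ be the germ at $x$ of the sum of the corresponding solutions from Lemma 7.

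Two admissible half-spaces for the same source, with normals $\theta$ and $\theta'$, give the same germ. Indeed, since $n\ge3$, there is a unit vector $\xi\perp\theta,\theta'$ with $\xi\cdot x\ge0$. The ray from $x$ in direction $\xi$ reaches $W$ while staying in both sets $U$. The two solutions agree on $W$, so they agree near $x$ by (U).

Passing to common refinements, we see that $\mathcal K_xF$ is independent of the partition and linear in $F$. The germs at nearby points fit together, and $\mathcal K_xF$ is the germ of $G_2F$ when $x\in W$.

Moreover, $\mathcal K_xL_2\phi=0$ if $\phi\in H^2_c(\mathcal A)$ and $\operatorname{dist}(x,\operatorname{supp}\phi)>d$. To see this, partition $\phi$ in the same way. Each $G_2L_2\phi_i=\phi_i$ vanishes on the corresponding set $U$, so the ray argument gives the zero germ.

For $u\in\mathcal E$, define the germ of $Tu$ at $x\in\overline X$ to be $\mathcal K_xL_2(\zeta u)$, where $\zeta\in C_c^\infty(Y)$ equals $1$ near $\overline{B(x,d)}$. By the previous paragraph, this does not depend on $\zeta$. For $x\in W$ it is the germ of $G_2L_2(\zeta u)=\zeta u$, that is, of $u$.

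Near any $x_1\in\overline X$ we can use one cutoff supported in $B(x_1,3d)$ and one partition of unity. Lemma 7, interior regularity and compactness of $\overline X$ then give the stated bounds. ∎

## 4. The weights

Let $0<\sigma\le1/4$ and $A\ge1$. From now on, the constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $n$. On $X$ put
$$s(x)=(x-e)\cdot e+\sigma|x-e|^2+2^{-9}.$$
Then $|s|\le1$, $|\nabla s|\approx1$ and $\nabla^2s=2\sigma I$.

Let $R(t)=\log(1+e^t)$ and $J=R'/R$. We have $-J'=J^2(1-Re^{-t})$, and
$$\frac{w}{1+w}\le\log(1+w)\le\frac{w(2+w)}{2(1+w)}\qquad(w>0).$$
Also $R(1+R)e^{-t}$ is bounded. It follows that
$$\frac1{1+R}\le J\le1,\qquad0<R''\le R'\le1,\qquad\tfrac12R'J^2\le-J'\le J^2,\qquad|J''|\lesssim J^3.\tag{5}$$

For integers $k\ge0$ define functions on $X$ by
$$t_k=-As+\min\{\tfrac12\log(n+2k),\,4A/\sigma\},$$
$$\rho_k=\frac\sigma AR(t_k),\qquad\omega_k=R'(t_k),\qquad\delta_k=AJ(t_k).$$
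The radius $\rho_k$ is the scale on which degree $k$ will be measured. For fixed $k$, as $A\to\infty$, it tends to zero where $s>0$ and stays bounded below where $s<0$.

By (5),
$$\rho_k\delta_k=\sigma\omega_k,\qquad\rho_k\le5,\qquad\delta_k^{-1}\le A^{-1}+\rho_k/\sigma\le6/\sigma.\tag{6}$$
Also $\rho_0\ge\sigma e^{-A}/(2A)$, and $\rho_k\ge3$ on $X$ for all sufficiently large $k$.

Again by (5), the sequences $\rho_k$ and $\omega_k$ are nondecreasing, while their quotients by $\sqrt{n+2k}$ are nonincreasing. Since $1/J\ge1$ and $0\le(1/J)'\le1$,
$$\delta_k\le\delta_j\le\delta_k\Big(1+\log\frac{n+2k}{n+2j}\Big)\qquad(j\le k).\tag{7}$$
In particular, consecutive terms of each of the three sequences are comparable.

Differentiating, and using $\sigma\le6\delta_k$, we get
$$-\nabla\log\rho_k=\delta_k\nabla s,\qquad|\nabla^l\log\rho_k|\lesssim\delta_k^l\quad(1\le l\le3),$$
$$-\nabla^2\log\rho_k\ge2\sigma\delta_kI+\tfrac12\omega_k\delta_k^2\,\nabla s\otimes\nabla s.$$

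Let $c_k=n(n+2)\cdots(n+2k-2)$, with empty products equal to $1$. Put
$$m_k=(k+1)\frac{\rho_1\cdots\rho_k}{\rho_k},\qquad e^{\varphi_k}=\frac{\sqrt{c_k}}{m_k},\qquad\mu_k=e^{\varphi_k-\varphi_{k+1}}=\frac{k+2}{k+1}\,\frac{\rho_k}{\sqrt{n+2k}}.$$
Thus $m_0=1/\rho_0$ and $m_1=2$. The sequence $\mu_k$ is nonincreasing, and $|\nabla\mu_k|\lesssim\delta_k\mu_k$. Finally put
$$P_k=\nabla\varphi_{k+1}=(\delta_1+\dots+\delta_k)\nabla s,\qquad P_0=0.$$
By (7), $\sum_{j=1}^k\delta_j^l\approx k\delta_k^l$ for $1\le l\le3$. Also $\omega_j\approx\omega_k$ for $k/2\le j\le k$. Therefore
$$|P_k|\approx k\delta_k,\qquad|\nabla^lP_k|\lesssim k\delta_k^{l+1}\ \ (l=1,2),\qquad\nabla P_k\gtrsim k\sigma\delta_kI+k\omega_k\delta_k^2\,\nabla s\otimes\nabla s.\tag{8}$$

## 5. The estimate for the Laplacian

Let $H_k$ be the space of complex harmonic polynomials in $z\in\mathbb R^n$ that are homogeneous of degree $k$. Give it the Fischer inner product $\langle a,b\rangle=a(\partial)\overline b$. Then $|b|^2=c_k|b|_S^2$, where $|\cdot|_S$ is the $L^2$ norm for normalized measure on the unit sphere. We write $\partial_j$ for derivatives in $z$ and $\nabla_j$ for derivatives in $x$.

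The adjoint of $\partial_j:H_{k+1}\to H_k$ is
$$Z_jb=z_jb-\frac{|z|^2\partial_jb}{2k+n-2}.$$
We have $\sum Z_j^2=0$. On $H_k$, direct calculation gives $\sum Z_j\partial_j=k$ and
$$\partial_iZ_j=\mathbf 1_{i=j}+Z_j\partial_i-\frac2{2k+n-2}Z_i\partial_j.\tag{9}$$
In particular $|\partial_jb|\le\sqrt k\,|b|$ and $|Z_jb|\le\sqrt{k+1}\,|b|$.

For $p\in H_k^n$ write $Z\cdot p=\sum Z_jp_j$ and $\partial\cdot p=\sum\partial_jp_j$. Put $\nabla_k^\pm=\nabla\pm P_k$, with components $\nabla^\pm_{k,i}$.

**Lemma 9.** *For $k\ge1$ and $b\in C_c^\infty(X;H_k)$,*
$$Q_k(b):=\int|Z\cdot\nabla_k^-b|^2-|\partial\cdot\nabla_k^+b|^2\ \gtrsim\int\omega_k\big(|\nabla b|+k\delta_k|b|\big)^2+\sigma k^2\delta_k|b|^2.$$

*Proof.* By (9), $\sum\partial_jZ_j$ acts on $H_{k-1}$ as the scalar
$$\lambda=k+n-2+\frac{n-2}{2k+n-4}.$$
Hence
$$(\Pi_+p)_i=\frac{\partial_i(Z\cdot p)}{k+1},\qquad(\Pi_-p)_i=\frac{Z_i(\partial\cdot p)}\lambda$$
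define orthogonal projections on $H_k^n$. Their ranges are orthogonal because $\sum\partial_j^2=0$. Put $\Pi_0=I-\Pi_+-\Pi_-$.

Let $\Omega_{ij}=z_i\partial_j-z_j\partial_i=Z_i\partial_j-Z_j\partial_i$, and define $(\mathbf Bp)_i=\sum_j\Omega_{ji}p_j$. By (9),
$$\mathbf B=k\Pi_+-\Pi_0-(k+n-2)\Pi_-.\tag{10}$$
We have $|Z\cdot p|^2=(k+1)|\Pi_+p|^2$ and $|\partial\cdot p|^2=\lambda|\Pi_-p|^2$. Comparing coefficients on the three ranges gives
$$|Z\cdot p|^2-|\partial\cdot p|^2-\Big(1+\frac3{4k}\Big)\langle\mathbf Bp,p\rangle\ge\frac14|p|^2.\tag{11}$$
Indeed, the three coefficients are $\frac14$, $1+\frac3{4k}$, and $\frac34+(n-2)\big(\frac3{4k}-\frac1{2k+n-4}\big)\ge\frac12$.

Put $m=(n-2)/2$ and $v=P_k/(k+m)$, and choose
$$p=\nabla b-(\mathbf B+m)(v\otimes b).$$
By (10), $Z\cdot p=Z\cdot\nabla_k^-b$ and $\partial\cdot p=\partial\cdot\nabla_k^+b$. It remains to compute $\int\langle\mathbf Bp,p\rangle$.

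For real $\xi$ let $\mathcal F(\xi)=|\mathbf B(\xi\otimes b)|^2$. Put $\Lambda_k=k(k+n-2)$, so that $\sum_{i<j}|\Omega_{ij}b|^2=\Lambda_k|b|^2$. Then $\mathcal F$ is a nonnegative quadratic form with
$$\operatorname{tr}\mathcal F=2\Lambda_k|b|^2,\qquad\mathcal F(\xi)\le\Lambda_k|\xi|^2|b|^2.$$
By antisymmetry, $\langle\mathbf B(\xi\otimes b),\xi\otimes b\rangle=0$. Expanding $\int\langle\mathbf Bp,p\rangle$ produces three terms.

1. The term $\int\langle\mathbf B\nabla b,\nabla b\rangle$ vanishes, by integration by parts and antisymmetry.

2. The cross term is $-2\operatorname{Re}\int\langle\mathbf M(v\otimes b),\nabla b\rangle$, where $\mathbf M=\mathbf B^2+m\mathbf B$. The identity $\sum_j[\Omega_{ji},\Omega_{lj}]=-(n-2)\Omega_{li}$ gives $\mathbf M_{il}=\mathbf M_{li}$. As $\mathbf M$ is self-adjoint, each entry is therefore self-adjoint. Integration by parts turns the cross term into
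$$\int\sum_{i,l}\nabla_iv_l\,\langle\mathbf M_{il}b,b\rangle=\int\operatorname{tr}(\mathcal F\,\nabla v).$$

3. By (10), $\mathbf B(\mathbf B+m)^2=\Lambda_k-\mathbf B^2+(\Lambda_k-2m+m^2)\mathbf B$. So the last term is $\int\Lambda_k|v|^2|b|^2-\mathcal F(v)$, whose integrand is nonnegative.

By (8), $|v|\approx\delta_k$ and $\nabla v\ge c\sigma\delta_kI+c\omega_k\,v\otimes v$ for some $c=c(n)\in(0,1]$. Since $c\omega_k\le1$, the three terms give
$$\int\langle\mathbf Bp,p\rangle\ge c\int(2\sigma\delta_k+\omega_k|v|^2)\Lambda_k|b|^2.$$
Combine this with (11) and $|\nabla b|\le|p|+Ck\delta_k|b|$. ∎

For a sequence $b_k\in C_c^\infty(X;H_k)$, with $b_{-1}=0$, put
$$y_k=\mu_k(\nabla_k^-)^2b_k+2Z\cdot\nabla_{k-1}^-b_{k-1},\qquad E_k=|\nabla b_k|+k\delta_k|b_k|,$$
$$\mathcal D^2=|b_0|^2+\sum_{k\ge0}\big(\omega_kE_k^2+k^2\delta_k|b_k|^2\big).$$
Here $(\nabla_k^\pm)^2=\sum_i\nabla^\pm_{k,i}\nabla^\pm_{k,i}$.

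**Proposition 10.** *There is $\sigma=\sigma(n)$ such that, for all $A\ge1$ and all finite sequences $(b_k)$,*
$$\int\mathcal D^2\lesssim\sum_k\int|y_k|^2.$$

*Proof.* Put $y_k'=\mu_{k+1}(\nabla_k^+)^2b_k-2\,\partial\cdot\nabla_{k+1}^+b_{k+1}$. Expand $\sum\|y_k\|^2-\sum\|y_k'\|^2$ and use $\mu_{k+1}\le\mu_k$. This gives
$$\sum\|y_k\|^2\ge4\sum Q_k(b_k)+\sum I_k+4\operatorname{Re}\sum_{k\ge1}C_k,\tag{12}$$
where $Q_0(b_0)=\|\nabla b_0\|^2$ and
$$I_k=\|\mu_k(\nabla_k^-)^2b_k\|^2-\|\mu_k(\nabla_k^+)^2b_k\|^2,$$
$$C_k=\int\mu_k\langle(\nabla_k^-)^2b_k,Z\cdot\nabla_{k-1}^-b_{k-1}\rangle+\int\mu_k\langle\partial\cdot\nabla_k^+b_k,(\nabla_{k-1}^+)^2b_{k-1}\rangle.$$

*The terms $I_k$.* We have $I_0=0$. For $k\ge1$, dropping the index,
$$I_k=-4\operatorname{Re}\int\mu^2\langle(\Delta+|P|^2)b,\ (2P\cdot\nabla+\operatorname{div}P)b\rangle.$$
Integration by parts and (8) give
$$|I_k|\lesssim\int\big(|\nabla(\mu^2P)|+\mu^2|\nabla P|\big)|\nabla b|^2+|\nabla(\mu^2\operatorname{div}P)|\,|b|\,|\nabla b|+|P|\,|\nabla(\mu^2|P|^2)|\,|b|^2\lesssim\int k\mu_k^2\delta_k^2E_k^2.$$
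Since $\sqrt k\,\mu_k\delta_k\lesssim\sigma\omega_k\le1$, we get $|I_k|\lesssim\sigma\int\omega_kE_k^2$.

*The terms $C_k$.* Write $w_j=\partial_jb_k$ and $u=b_{k-1}$. Operators acting on $w_j$ carry the index $k$, and those acting on $u$ carry the index $k-1$; we display only their coordinate indices. Write $\equiv$ for equality up to $O(\int\sqrt k\,\mu_k\delta_kE_kE_{k-1})$. Two operations produce errors of this size.

- Moving an outer derivative across the inner product turns $\nabla^\pm$ into $-\nabla^\mp$. The errors involve $\nabla\mu_k=O(\mu_k\delta_k)$ and $P_k-P_{k-1}=O(\delta_k)$, multiplied by $|\nabla^\pm w|\,|\nabla^\pm u|\lesssim\sqrt kE_kE_{k-1}$.
- Commuting $\nabla_i^+$ with $\nabla_j^-$ produces $-2\nabla_iP_j$. Here we use $|\nabla P_l|\,|b_l|\lesssim\delta_lE_l$ for $l=k-1,k$, which also holds for $l=0$.

Summing over $i$ and $j$, the first integral in $C_k$ is
$$\begin{aligned}\int\mu_k\langle\nabla_i^-\nabla_i^-w_j,\nabla_j^-u\rangle&\equiv-\int\mu_k\langle\nabla_i^-w_j,\nabla_j^-\nabla_i^+u\rangle\\&\equiv\int\mu_k\langle\nabla_i^-\nabla_j^+w_j,\nabla_i^+u\rangle\\&\equiv-\int\mu_k\langle\nabla_j^+w_j,\nabla_i^+\nabla_i^+u\rangle.\end{aligned}$$
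The last expression is minus the second integral in $C_k$. Hence
$$|C_k|\lesssim\sigma\int\omega_kE_k^2+\omega_{k-1}E_{k-1}^2.$$

For $\sigma$ small depending only on $n$, Lemma 9 and the value of $Q_0$ show that these errors total at most $2\sum Q_k(b_k)$. By (12), $\sum\|y_k\|^2\ge2\sum Q_k(b_k)$. Apply Lemma 9 again, and Poincaré's inequality for $b_0$. ∎

From now on $\sigma$ is fixed. By (6),
$$\delta_k\gtrsim1,\qquad\rho_k^2\lesssim\rho_k^2\delta_k\lesssim\omega_k,\qquad\delta_k^{-1}\lesssim A^{-1}+\rho_k,\qquad\log(1/\rho_0)\lesssim A.\tag{13}$$

## 6. Bounded lower-order terms

Assume $|\beta_j|+|q_j|\le\kappa$ on $Y$, where $\kappa=\kappa(n)$ will be small. Write $L_2=\Delta-\mathcal V$.

Fix $x\in X$. For a harmonic polynomial $h$, write $h(x+z)=\sum h^{(k)}(z)$ with $h^{(k)}\in H_k$, and put
$$\|h\|_x^2=\sum m_k^2|h^{(k)}|_S^2=\sum e^{-2\varphi_k}|h^{(k)}|^2.$$

For a function $f$ on $Y$, extended by zero, let $f(r)$ denote $f(x+r\,\cdot)$ on the unit sphere. Let $f_k(r)$ be its spherical harmonic component of degree $k$. Define
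$$\Theta(r)=\prod_{j\ge1}\max(1,r/\rho_j),\qquad[f]=\operatorname*{ess\,sup}_{0<r<1}\frac{|f(r)|_S}{\Theta(r)},\qquad[u]_1=[u]+[\nabla u].$$
The gradient is taken in $Y$ before extending by zero.

Let $\Phi$ be the Newtonian kernel, normalized so that $\mathcal Nf=\Phi*f$ solves $\Delta\mathcal Nf=f$. Let $\Phi(z-w)=\sum\Phi_k(z,w)$ be its Taylor expansion in $z$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Put
$$\chi_k=\chi\Big((k+1)\log\frac{|y'-x|}{\rho_k(x)}\Big),$$
$$M_xf(y)=\sum_k\int_Y\chi_k\,\Phi_k(y-x,y'-x)f(y')\,dy',\qquad\mathcal N_x=\mathcal N-M_x.$$
The sum is finite, because $\rho_k\ge3$ for large $k$. Thus $M_xf$ is a harmonic polynomial, $\Delta\mathcal N_xf=f$, and $M_x:L^2(Y)\to H^1(Y)$ depends smoothly on $x$.

**Lemma 11.** *Let $h$ be a harmonic polynomial and $f\in L^\infty(Y)$.*

(i) $[h]_1\lesssim\|h\|_x$.

(ii) $[\mathcal N_xf]_1\lesssim[f]$.

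(iii) *There are $\alpha_k\ge0$ with $\sup\alpha_k^2+\sum\alpha_k^2/\delta_k\lesssim[f]^2$ such that*
$$m_k\big|((\nabla_xM_x)f)^{(k)}\big|_S\lesssim(k+1)^{1/2}\alpha_k,\qquad m_k\big|((\Delta_xM_x)f)^{(k)}\big|_S\lesssim(k+1)^{3/2}\rho_k^{-1}\alpha_k.$$

*Proof.* (i) We have $|h^{(0)}|\le5\|h\|_x$ and
$$|h(r)|_S^2=\sum r^{2k}|h^{(k)}|_S^2,\qquad|\nabla h(r)|_S^2=\sum k(2k+n-2)r^{2k-2}|h^{(k)}|_S^2.$$
Now use $(k+1)r^{k-1}\le m_k\Theta(r)$ for $k\ge1$.

(ii) The degree $k$ component of $u=\mathcal N_xf$ is
$$u_k(r)=\frac{-1}{2k+n-2}\Big(\int_0^rt\,(t/r)^{k+n-2}f_k(t)\,dt+\int_0^1(\mathbf 1_{t>r}-\chi_k)\,t\,(r/t)^kf_k(t)\,dt\Big).\tag{14}$$
The second integrand vanishes unless $r<t<\rho_k$ or $e^{-1/(k+1)}\rho_k<t\le r$.

For $k\ge1$, the slope of $\log\Theta$ as a function of $\log t$ is at most $k-1$ below $\rho_k$ and at least $k$ above it. So in both cases $(r/t)^{k-1}\Theta(t)\lesssim\Theta(r)$. For $k=0$ we have $\Theta(t)\le\Theta(r)$ in both cases.

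When (14) is differentiated in $r$, the boundary terms cancel. Hence
$$|u_k(r)|_S+|u_k'(r)|_S+\frac kr|u_k(r)|_S\lesssim\Theta(r)\int_0^1\frac{|f_k(t)|_S}{\Theta(t)}\,dt.$$
Take the $\ell^2$ norm in $k$ and use Minkowski's inequality.

(iii) Translation invariance of $\Phi(z-w)$ gives $\nabla_w\Phi_k=-\nabla_z\Phi_{k+1}$. With the convention $\chi_{-1}=\chi_0$, summation by parts therefore gives
$$\nabla_x\sum\chi_k\Phi_k=\sum\big(\nabla_x\chi_k+(\chi_{k-1}-\chi_k)\nabla_y\big)\Phi_k.$$
Applying this twice and using $\Delta_y\Phi_k=0$,
$$\Delta_x\sum\chi_k\Phi_k=\sum\big(\Delta_x\chi_k+2\nabla_x(\chi_{k-1}-\chi_k)\cdot\nabla_y\big)\Phi_k.$$

The coefficients in the $k$th terms vanish unless $t=|y'-x|$ lies in
$$\mathcal I_k=[e^{-3/(k+1)}\rho_k,\rho_k]\cap(0,1).$$
Moreover $|\nabla_x\chi_k|\lesssim(k+1)/\rho_k$ and $|\Delta_x\chi_k|\lesssim(k+1)^2/\rho_k^2$. On each sphere $|y'-x|=t$ these coefficients are affine in $y'$. So the $k$th terms involve only the components $f_j$ with $|j-k|\le1$. Put
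$$\vartheta_k^2=\int_{\mathcal I_k}\sum_{|j-k|\le1}\frac{|f_j(t)|_S^2}{\Theta(t)^2}\,\frac{dt}t.$$

For $t\in\mathcal I_k$,
$$\frac{m_kt^{1-k}}{k+1}\lesssim\frac{\rho_1\cdots\rho_k}{\rho_k^k}\le\frac1{\Theta(t)}.$$
Let $l\in\{1,2\}$ be the order of differentiation. By Cauchy–Schwarz, the part of the $k$th term without $\nabla_y$ is an element of $H_k$ whose norm $m_k|\cdot|_S$ is
$$\lesssim\Big(\frac{k+1}{\rho_k}\Big)^l\frac{\rho_k}{\sqrt{k+1}}\,\vartheta_k.$$
The part with $\nabla_y$ lies in $H_{k-1}$ and obeys the same bound in the norm $m_{k-1}|\cdot|_S$. Indeed, it has one derivative fewer on the cutoffs, $\nabla_y$ costs a factor $O(k)$, and $m_{k-1}\approx m_k/\rho_k$. So the stated bounds hold with $\alpha_k=\vartheta_k+\vartheta_{k+1}$.

Clearly $\vartheta_k\lesssim[f]$. By (13),
$$\sum_k\frac{\vartheta_k^2}{\delta_k}\lesssim[f]^2\int_{e^{-3}\rho_0}^1(A^{-1}+t)\frac{dt}t\lesssim[f]^2.\qquad∎$$

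Suppose $u\in H^1(Y)$ and $u-\mathcal N_x\mathcal Vu=h$ is a harmonic polynomial. The usual bootstrap gives $u\in C^1(\overline Y)$, so $[u]_1$ is finite. For small $\kappa$, Lemma 11 then gives
$$[u]_1\lesssim\|h\|_x,\qquad[\mathcal Vu]\lesssim\kappa\|h\|_x.\tag{15}$$
In particular $I-\mathcal N_x\mathcal V$ is injective. Since $\mathcal N_x\mathcal V$ is compact on $H^1(Y)$, the inverse
$$S_x=(I-\mathcal N_x\mathcal V)^{-1}$$
exists and is smooth in $x$. It maps harmonic polynomials into $\mathcal E$. For a functional $\mathfrak f\in\mathcal E^*$ define
$$|\!|\!|\mathfrak f|\!|\!|_x=\sup\{|\mathfrak f(S_xh)|:\|h\|_x\le1\}.$$

**Proposition 12.** *If $\kappa=\kappa(n)$ is small, then for all $A\ge1$ and all compactly supported $K\in H^2(X;\mathcal E^*)$,*
$$\int_X\rho_0^{-2}\,|\!|\!|K_x|\!|\!|_x^2\,dx\lesssim\int_X|\!|\!|(L_1K)_x|\!|\!|_x^2\,dx,$$
*where $L_1$ acts in the variable $x$.*

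*Proof.* For fixed $A$, (15) gives $|\!|\!|\cdot|\!|\!|_x\le C_A\|\cdot\|_{\mathcal E^*}$. By mollification we may therefore assume that $K$ is smooth. Extend $K_x$ to $H^1(Y)$ by composing with the orthogonal projection onto $\mathcal E$, and put $\ell_x=K_xS_x$.

On harmonic polynomials, write
$$\ell_x(h)=\sum_ka_k(x;\partial)h^{(k)},\qquad a_k(x)\in H_k.$$
Call $e^{\varphi_k}a_k$ the *weighted coefficients* of $\ell_x$. Their $\ell^2$ norm is the norm dual to $\|\cdot\|_x$.

Put $b_k=e^{\varphi_{k+1}}a_k$. For fixed $h$ we have $\nabla_jh^{(k)}=\partial_jh^{(k+1)}$. Since $\sum Z_j^2=0$, the weighted coefficients of $\ell$, $\nabla_j\ell$ and $\Delta\ell$ are respectively
$$\mu_kb_k,\qquad\mu_k\nabla^-_{k,j}b_k+Z_jb_{k-1},\qquad y_k.\tag{16}$$
By (13), the first two sequences have $\ell^2$ norms $O(\rho_0\mathcal D)$ and $O(\mathcal D)$.

The map $x\mapsto\ell_x\in H^1(Y)^*$ is smooth, and $Y\subset B(x,1)$. So $\sqrt{c_k}\,a_k$ and its first two derivatives grow at most polynomially in $k$. On the other hand $m_k\ge c_A3^k$. Hence $b_k$ and its first two derivatives decay geometrically, and Proposition 10 applies by truncation.

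Now differentiate the identity $K_x=\ell_x(I-\mathcal N\mathcal V+M_x\mathcal V)$. Apply the result to $u=S_xh$, where $\|h\|_x\le1$, and put $f=\mathcal Vu$. We get
$$\begin{aligned}(\nabla K)(u)&=(\nabla\ell)(h)+\ell((\nabla M)f),\\(\Delta K)(u)&=(\Delta\ell)(h)+2\sum_j(\nabla_j\ell)((\nabla_jM)f)+\ell((\Delta M)f).\end{aligned}$$
By (16) and Lemma 11(iii), every term containing $M$ is at most a constant times
$$\sum_k\big((k+1)|b_k|+\rho_kE_k+k|b_{k-1}|\big)\alpha_k\lesssim\mathcal D\,[f]\lesssim\kappa\mathcal D.$$
For the two terms containing $|b_0|$ we used the bound on $\sup\alpha_k$. For the others we used Cauchy–Schwarz with weights $\delta_k$, and (13).

Consequently
$$|\!|\!|K|\!|\!|_x\lesssim\rho_0\mathcal D,\qquad|\!|\!|\nabla K|\!|\!|_x\lesssim\mathcal D.$$
Since $\Delta K=L_1K-\beta_1\cdot\nabla K-q_1K$, we also have
$$\Big(\sum_k|y_k|^2\Big)^{1/2}\le|\!|\!|L_1K|\!|\!|_x+C\kappa\mathcal D.$$
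For small $\kappa$, Proposition 10 gives $\int\mathcal D^2\lesssim\int|\!|\!|L_1K|\!|\!|_x^2$. The result follows. ∎

## 7. Proof of Theorem 4

The constants $\sigma$ and $\kappa$ depend only on $n$. Put $d=2^{-11}\sigma$. Then fix $\varepsilon$ so small that Proposition 8 applies and $|\beta_j|+|q_j|\le\kappa$ on $Y$. Only $A$ remains free.

Take $\zeta\in C_c^\infty(X)$ equal to $1$ on $B(e,1/8)$, and set
$$K_x(u)=\zeta(x)\big(Tu(x)-u(x)\big),\qquad u\in\mathcal E.$$
This does not depend on $A$. By Proposition 8 and interior regularity, $K\in C^1_c(X;\mathcal E^*)$, and
$$(L_1K)(u)=\zeta\big((\beta_2-\beta_1)\cdot\nabla u+(q_2-q_1)u\big)+[L_1,\zeta](Tu-u).\tag{17}$$
So $\Delta K$ is bounded. Since $\mathcal E^*$ is a Hilbert space, Plancherel's theorem gives $K\in H^2(X;\mathcal E^*)$.

**A bound independent of $A$.** Let $u=S_xh$ with $\|h\|_x\le1$. Since $\Theta(r)=1$ for $r\le\rho_0$, (15) gives $|u(x)|+|\nabla u(x)|\lesssim1$. This bounds the first term in (17).

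The commutator term vanishes unless $|x|\le1$ and $|x-e|\ge1/8$. At such points $(x-e)\cdot e\le-|x-e|^2/2$, so $s(x)\le-2^{-9}$. As $R(t)\ge t$, this gives
$$\rho_0(x)\ge2^{-9}\sigma=4d.$$
Hence $\|u\|_{H^1(B(x,4d))}\lesssim1$ by (15), and (4) bounds the commutator term.

Thus $|\!|\!|L_1K|\!|\!|_x$ is bounded independently of $x$ and $A$. Let $A\to\infty$ through the integers. Proposition 12 and Fatou's lemma give
$$\Xi(x):=\liminf_{A\to\infty}\rho_0^{-1}|\!|\!|K_x|\!|\!|_x<\infty\qquad\text{for a.e. }x\in X.\tag{18}$$

**The limit.** Let $O=B(e,2^{-9})$. On $O$ we have $\zeta=1$ and $s>0$, so $\rho_0(x)\to0$ as $A\to\infty$.

For small $\kappa$, the operator $I-\mathcal N\mathcal V$ is invertible on $C^1(\overline Y)$. Let $\mathcal U\subset\mathcal E$ be the $(n+1)$-dimensional space of solutions
$$u=(I-\mathcal N\mathcal V)^{-1}h_0,\qquad h_0\text{ affine}.$$
For such $u$ put $f=\mathcal Vu$. Then $u=S_xh$ with $h=h_0+M_xf$. For $x\in O$,
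$$h(x)\longrightarrow h_0(x)+\mathcal Nf(x)=u(x)\qquad(A\to\infty).$$
For $k\ge1$ we have $t\ge e^{-1/(k+1)}\rho_k$ on the support of $\chi_k$. Hence
$$m_k|(M_xf)^{(k)}|_S\lesssim\rho_1\cdots\rho_{k-1}\int_0^1\chi_k\,t^{1-k}|f_k(t)|_S\,dt\lesssim\int_0^1|f_k(t)|_S\,dt.$$
By Minkowski's inequality and $m_1=2$, the sum $\sum_{k\ge1}m_k^2|h^{(k)}|_S^2$ is bounded independently of $A$. Since $m_0=1/\rho_0$, it follows that $\rho_0\|h\|_x\to|u(x)|$.

Now $|K_x(u)|\le|\!|\!|K_x|\!|\!|_x\|h\|_x$. So (18) gives, for a.e. $x\in O$,
$$|Tu(x)-u(x)|\le\Xi(x)\,|u(x)|\qquad\text{for all }u\in\mathcal U.\tag{19}$$

**Conclusion.** Let $u_0,u_1,\dots,u_n\in\mathcal U$ correspond to $h_0=1,y_1,\dots,y_n$. They are within $O(\kappa)$ of these functions in $C^1(\overline Y)$. For small $\kappa$, therefore, $u_0$ has no zeros, and the vectors $(u_i,\nabla u_i)$ form a basis of $\mathbb C^{n+1}$ at every point.

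Put $g=Tu_0/u_0\in C^1(O)\cap H^2_{\rm loc}(O)$. It equals $1$ on the nonempty open set $O\cap W$. Applying (19) to $u-\frac{u(x)}{u_0(x)}u_0$ shows that $Tu=gu$ on $O$ for every $u\in\mathcal U$. Therefore
$$0=L_1(gu)-gL_2u=\big(2\nabla g+(\beta_1-\beta_2)g\big)\cdot\nabla u+(L_1g-q_2g)\,u\qquad\text{a.e. in }O.$$
Taking $u=u_0,\dots,u_n$ gives (1). This proves Theorem 4, and with it Theorems 1–3. ∎
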